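\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{qAlph}{Question}
\renewcommand{\theqAlph}{\Alph{qAlph}}
\newtheorem{thmAlph}[qAlph]{Theorem}
\newtheorem{conjAlph}[qAlph]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\GZip}{\mathop{\text{$G$-{\tt Zip}}}\nolimits}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Lscr}{\mathscr L}
\newcommand{\Vscr}{\mathscr V}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\WW}{\mathbb W}
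\newcommand{\fp}{\mathbf F_p}
\newcommand{\ofr}{\mathfrak o}
\newcommand{\ufr}{\mathfrak u}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\pf}{\mathrm{pf}}
\DeclareMathOperator{\Sbt}{Sbt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}

\title[Cones of flag strata]{Global sections cones of flag strata on crystalline $\GZip$-schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a proper scheme with a smooth morphism to a stack of $G$-zips of minuscule type, surjective on each connected component. Assume that the $G$-zip lifts to Witt vectors, as it does when it comes from an $F$-crystal with $G$-structure. We show that on every flag stratum, the cone of weights of nonzero sections is computed, up to its boundary, by the stacks of truncated displays. For strata whose generic $G$-zip is minimal, we determine the boundary as well. In particular, the cone conjecture of Goldring--Koskivirta holds for all such $X$, in every Dynkin type and every characteristic $p>0$.
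\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the principle, put forward by Goldring and Koskivirta \cite{GK18}, that global invariants of a scheme in characteristic $p$ can be read off from the target of its period map. Let $G$ be a connected reductive $\fp$-group, $\mu$ a cocharacter and $\Xcal=\GZip^\mu$ the stack of $G$-zips of \cite{PWZ}. Consider a smooth morphism $\zeta:X\to\Xcal$. The flag space $Y\to X$ carries line bundles $\Lscr(\lambda)$, whose direct images are the automorphic bundles $\Vscr(\lambda)$. It has closed strata $\overline Y_w$ indexed by the Weyl group $W$. Bundles and strata are pulled back from the stack of zip flags $\Ycal$.

Write $C_{Y,w}$ for the cone of those $\lambda$ such that a positive power of $\Lscr(\lambda)$ has a nonzero section on $\overline Y_w$, and $C_{\Ycal,w}$ for its analogue on $\Ycal$.

\begin{qAlph}\label{q-intro}
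Is $C_{Y,w}$ determined by group theory? When is it equal to $C_{\Ycal,w}$?
\end{qAlph}

The second half is \cite[Question 2.1.4]{GK18}.

\subsection*{The cone conjecture}
For the longest element $w_0$, the two cones are the global sections cones $C_X$ and $C_\Xcal$ of the bundles $\Vscr(\lambda)$.

\begin{conjAlph}[{\cite[Conjecture C]{GK18}}]\label{conj-intro}
Suppose that $(G,\mu)$ is of connected-Hodge-type, that $\zeta$ is smooth and surjective on each connected component, and that regular functions on each $\overline Y_w$ are locally constant. Then $C_X=C_\Xcal$.
\end{conjAlph}

The main theorem of \cite{GK18} proves this in types $A_1^n$, $C_2$ and split $A_2$, together with the equality $C_{Y,w}=C_{\Ycal,w}$ for certain strata of these groups. That equality does not hold for all $w$: it fails on some strata of Hilbert modular varieties (see \cite{DK25,KosHilb}). An answer to Question~\ref{q-intro} for all strata must therefore involve a finer object than the stack of $G$-zips.

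\subsection*{Truncated displays}
From now on $\mu$ is minuscule and noncentral. This includes the proper zip data of connected-Hodge-type, and also data of types $E_6$ and $E_7$. After perfection, $\Xcal$ is the first step in the tower of stacks of $d$-truncated displays, which are the group-theoretic counterparts of truncated Barsotti--Tate groups. Each step has flag strata, and so we get cones
\[
C_{\Ycal,w}=C^1_w\subset C^2_w\subset\cdots,\qquad C_w^\infty:=\bigcup_d C_w^d ,
\]
which depend only on $(G,\mu,w)$. We call $\zeta$ \emph{crystalline} if, over the perfection of $X$, it lifts to every step of the tower (Definition~\ref{def-lift}). For example, the $G$-zip of an abelian scheme with crystalline tensors has this property.

\begin{thmAlph}[Theorem \ref{th-approx}]\label{th-all}
Assume that:
\begin{enumerate}[(i)]
\item $X$ is proper;
\item $\zeta$ is smooth, and surjective on each connected component of $X$;
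\item $\zeta$ is crystalline.
\end{enumerate}
Then for every $w\in W$,
\[
C_w^\infty\subset C_{Y,w}\subset\overline{C_w^\infty},
\]
where $\overline{C_w^\infty}$ is the closed real cone spanned by $C_w^\infty$. Thus $C_{Y,w}$ and $C_w^\infty$ have the same closure and agree in its interior.
\end{thmAlph}

In the next theorem there is no ambiguity on the boundary. A $G$-zip is \emph{minimal} if its lift to each level $d$ is unique up to isomorphism. \emph{Straight} elements are defined by a length condition in the affine Weyl group (\S\ref{sec-straight}). The cone $C_{\Sbt,w}$ of partial Hasse invariants is the explicit polyhedral cone \eqref{eq-sbt}.

\begin{thmAlph}[\S\ref{sec-proof-exact}]\label{th-exact}
Assume \textnormal{(i)--(iii)}.
\begin{enumerate}[(a)]
\item If $\overline\Ycal_w\to\Xcal$ is surjective, then $C_{Y,w}=C_{\Ycal,w}$. In particular, $C_X=C_\Xcal$.
\item If $G$ is split and the image of $\overline\Ycal_w$ in $\Xcal$ is a divisor, then $C_{Y,w}=C_{\Ycal,w}$.
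\item If $w$ is straight, then $C_{Y,w}=C_{\Ycal,w}=C_{\Sbt,w}$.
\item If the generic $G$-zip on $\overline\Ycal_w$ is minimal, then $C_{Y,w}=C_w^d$ for some $d$ depending only on $(G,\mu,w)$.
\end{enumerate}
\end{thmAlph}

Both theorems hold for every $p$, and for each irreducible component of $\overline Y_w$ separately. They apply to Hodge-type Shimura varieties (\S\ref{sec-shimura}), but their proofs use neither Hecke operators nor isogenies. Hypotheses (i) and (iii) are more restrictive than those of Conjecture~\ref{conj-intro}; \S\ref{sec-conclusion} lists what is left open.

\subsection*{Earlier work}
For Hilbert modular varieties, $C_X=C_\Xcal$ was also proved by Diamond--Kassaei \cite{DK17}. Goldring--Koskivirta \cite{GKdiv} treated $GSp(6)$ for $p\geq5$, $GL(4)$, $GU(3)$, and $GU(4)$ outside signature $(2,2)$. Koskivirta \cite{KosSiegel} treats the Siegel modular varieties of all degrees, using embedded Hilbert modular varieties.

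As for smaller strata, the cones in type $A_1^n$ are studied in \cite{KosHilb,DK25}. In \cite{GKGS}, the equality $C_{Y,w}=C_{\Sbt,w}$ is proved for split unitary groups of signature $(n-1,1)$ and $w\leq z$, with $z$ as in \S\ref{sec-zip}, and a generalization to split groups is conjectured. Since $z$ is always straight, Theorem~\ref{th-exact}(c) gives the case $w=z$ for all groups. Part (b) covers, under (i)--(iii), the two strata left undecided in \cite[Theorem 5.1.1]{GK18}.

\subsection*{Outline}
In \S\ref{sec-review} we fix notation for zips and displays. The cones are defined in \S\ref{sec-cones}, where we state a version of Theorem~\ref{th-all} at finite level $d$, with an error of order $p^{-d}$. The tools are set up in \S\ref{sec-strategy}. Theorem~\ref{th-all} is proved in \S\ref{sec-arbitrary} and Theorem~\ref{th-exact} in \S\ref{sec-exact}.

\section{Review of zip data, flag strata and displays}\label{sec-review}

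\subsection{Zip data and flag strata (\cite{PWZ}, \cite[\S1]{GK18}, \cite[\S1.2]{GKdiv})}\label{sec-zip}
Let $k=\overline{\mathbf F}_p$ and let $\varphi$ be the Frobenius of $G$. Fix a Borel pair $(B,T)$ over $\fp$. The roots of $B$ are the negative ones, and we take $\mu\in X_*(T)$ dominant. Let $P\supset B$ and $P^+$ be the opposite parabolics defined by $\mu$, with common Levi $L$ and unipotent radicals $U$ and $U^+$. Let $I$ be the set of simple roots of $L$, and $Q=\varphi(P^+)$. Put
\[
\gfr=\operatorname{Lie}G,\qquad \ufr=\operatorname{Lie}U,\qquad n=\dim\ufr\geq1 .
\]
Since $\mu$ is minuscule, $U$ is commutative and $P$ acts on $\ufr$ through $L$.

The zip group $E\subset P\times Q$ consists of the pairs $(x,y)$ such that $\varphi$ maps the Levi part of $x$ to that of $y$. It acts on $G$ by $g\mapsto xgy^{-1}$. With $E'=E\cap(B\times G)$, we have $\Xcal=[E\backslash G]$, $\Ycal=[E'\backslash G]$ and $Y=X\times_\Xcal\Ycal$. Put $z=\varphi(w_{0,I})w_0$, where $w_{0,I}$ is the longest element of the Weyl group of $L$. The closed flag strata are
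\[
\overline\Ycal_w=[E'\backslash G_w],\qquad G_w:=\overline{BwB}\,z^{-1},
\]
and $\overline Y_w$ is the preimage of $\overline\Ycal_w$. The variety $G_w$ is normal. If $\zeta$ is smooth, then $\overline Y_w$ is normal too, so its irreducible components are disjoint.

We regard $\lambda\in X^*(T)$ as a character of $E'$ through the first projection. A function $f$ has \emph{weight} $\lambda$ if $f(h\cdot x)=\lambda(h)f(x)$. The sections of $\Lscr(\lambda)$ on $\overline\Ycal_w$ are the regular functions of weight $\lambda$ on $G_w$.

\subsection{Truncated displays (cf.\ \cite{BP}, \cite[\S5]{XZ})}\label{sec-displays}
We use perfections $(\cdot)^\pf$ of $k$-schemes of finite type, as in \cite[Appendix A]{Zhu}. Perfection does not change the points with values in a perfect ring. Every function on a perfection has a $p$-power defined on the original scheme, so saturated cones do not change either.

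Lift $G$ to a reductive $\ZZ_p$-group $\Gcal$, together with $B$ and $T$, and lift $\mu$ to the Witt ring $\WW(k)$. For a perfect $k$-algebra $\Lambda$, set $K(\Lambda)=\Gcal(\WW(\Lambda))$ and $G_d(\Lambda)=\Gcal(\WW(\Lambda)/p^d)$. Let $\sigma$ be the Witt vector Frobenius, and $K_\mu\subset K$ the preimage of $P$. Each $h\in K_\mu$ is uniquely a product $u(x)\,l\,u^+(py)$, where $l$ lies in the Levi subgroup and $u,u^+$ parametrize the vector groups $U,U^+$. Hence
\[
h^\dagger:=\mu(p)^{-1}h\mu(p)=u(px)\,l\,u^+(y)
\]
lies in $K$. The group $K_\mu$ acts on $K$ by $h\cdot g=hg\,\sigma(h^\dagger)^{-1}$. Under the substitution $b=g\,\sigma(\mu(p))^{-1}$, this becomes $\sigma$-conjugation $b\mapsto hb\sigma(h)^{-1}$.

Let $E_d\subset G_d\times G_d$ be the image of $h\mapsto(h,\sigma(h^\dagger))$. It is a closed subgroup acting on $G_d$, and it is parametrized by $(x,l,y)$ modulo $p^d$. Thus $\dim E_d=d\dim G$ and $E_1=E^\pf$, and $E_{d+1}\to E_d$ is surjective with connected unipotent kernel.

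Let $E'_d\subset E_d$ and $G_{d,w}\subset G_d$ be the preimages of $E'$ and $G_w$. The group $E_d'$ is connected and solvable. The scheme $G_{d,w}$ is affine, irreducible and normal, and
\begin{equation}\label{eq-dim}
\dim E'_d+\ell(w)=\dim G_{d,w}+n .
\end{equation}

\begin{definition}\label{def-lift}
A \underline{lift of level $d$} of $\zeta$ is an $E_d$-torsor $\Pcal\to X^\pf$ with an equivariant map $g:\Pcal\to G_d$, whose reduction to level one is the perfection of $\zeta$. We say that $\zeta$ is \underline{crystalline} if it has a lift of each level.
\end{definition}

Given such a lift, $\Pcal$ is also an $E'_d$-torsor over $Y^\pf$. For $V\subset Y$ we write $\Pcal_V$ for its restriction to $V^\pf$.

\section{The cones}\label{sec-cones}

\subsection{Cones of level $d$}
Let $C_w^d$ be the set of $\lambda\in X^*(T)$ such that, for some $\delta\geq1$, there is a nonzero regular function on $G_{d,w}$ of weight $\delta\lambda$ under $E'_d$. For an irreducible component $V$ of $\overline Y_w$, let $C_V$ be the set of $\lambda$ with $H^0(V,\Lscr(\delta\lambda))\neq0$ for some $\delta\geq1$. These sets are saturated submonoids of $X^*(T)$. For smooth $\zeta$, the cone $C_{Y,w}$ is the union of the $C_V$. Fix a norm on $X^*(T)_\RR$.

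\begin{theorem}\label{th-approx}
There are constants $c$ and $d_0$, depending only on $(G,\mu)$, with the following property. Suppose that $(X,\zeta)$ satisfies \textnormal{(i)} and \textnormal{(ii)} and has a lift of level $d\geq d_0$. Let $V$ be an irreducible component of $\overline Y_w$. Then $C_w^d\subset C_V$, and every $\lambda\in C_V$ is at distance at most $cp^{-d}|\lambda|$ from $\QQ_{\geq0}\,C_w^d$.
\end{theorem}

Letting $d\to\infty$ gives the two inclusions of Theorem~\ref{th-all}. Its last assertion follows, because a lattice point in the interior of $\overline{C^\infty_w}$ is a positive rational combination of elements of $C_w^\infty$.

\subsection{Crystals and Shimura varieties}\label{sec-shimura}
Consider a $\Gcal$-torsor over $\WW(\Ocal_{X^\pf})$ with a Frobenius which \'etale locally lies in $K\sigma(\mu(p))^{-1}K$. The trivializations in which the Frobenius has the form $g\,\sigma(\mu(p))^{-1}$, with $g\in K$, form a $K_\mu$-torsor. Its truncations are lifts of all levels. So a $G$-zip which is the reduction of such an $F$-crystal is crystalline.

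Now let $X$ be the special fiber of a Hodge-type Shimura variety with hyperspecial level at $p>2$. If it is not proper, replace it by a smooth projective toroidal compactification. Condition (ii) holds by \cite{Zhang}, \cite[Theorem 6.2.1]{GK19}, \cite[Theorem 1.2]{And} and \cite[Proposition 6.20]{WZ}; these results are collected in \cite[\S1.1.4]{GKGS}. The $G$-zip is the reduction of the Dieudonn\'e crystal with its tensors, which is logarithmic along the boundary \cite[\S1.3, \S4.3]{MP}. Evaluating that crystal on $\WW(\Ocal_{X^\pf})$, with the Teichm\"uller log structure, gives an $F$-crystal as above (compare \cite[\S7.2]{XZ} and, at the boundary, \cite{Inoue,MW}). Hence (iii) holds too. This example is not used in the proofs.

\section{Strategy of proof}\label{sec-strategy}

A section of $\Lscr(\lambda)$ on $V$ is a function $f$ of weight $\lambda$ on $\Pcal_V$, and we would like to take its norm along $g:\Pcal_V\to G_{d,w}$. This map is not proper. We show that its fibers go to infinity only in the $n$ directions of $\ufr$, measured by the last Witt coordinate of $E_d$. The leading term of $f$ at infinity does have a norm, which is a polynomial on $\ufr$ with coefficients in $k[G_{d,w}]$. The character $\lambda$ involves only the first Witt coordinate, whose poles are smaller than those of the last one by a factor of order $p^{d}$. So this polynomial has very small degree relative to its weight, and one of its coefficients has nearly the required weight.

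\subsection{A negativity lemma}
The numerical dimension $\nu(N)$ of a nef divisor $N$ on a proper variety is the largest dimension of a subvariety on which $N$ is big. It is invariant under pullback by proper surjections. If $H$ is ample and the variety has dimension $t$, then $\nu(N)$ is the largest $j$ with $N^jH^{t-j}>0$. The following is a numerical variant of the classical negativity lemma (cf.\ \cite[Lemma 3.39]{KM}).

\begin{lemma}\label{lem-neg}
Let $N$ be a nef divisor and $\Delta\neq0$ an effective $\QQ$-divisor on a smooth projective variety. Suppose that for some $c$ and every component $F$ of $\Delta$, the class $(\Delta+cN)|_F$ is the sum of an effective and a nef class. Then $\nu(N|_F)\geq\nu(N)-1$ for some component $F$.
\end{lemma}

\begin{proof}
Suppose that $j:=\max_F\nu(N|_F)\leq\nu(N)-2$. Let $t$ be the dimension and $H$ an ample divisor, and put $(x,y)=x\cdot y\cdot N^jH^{t-j-2}$. This form has at most one positive eigenvalue. Indeed, it is the limit of the forms obtained on replacing $N$ by $N+\epsilon H$, and the Hodge index theorem applies to those. Since $(N,N)>0$, the form is negative semidefinite on $N^\perp$.

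We have $(N,\Delta)=0$ and $(\Delta,\Delta)=(\Delta+cN,\Delta)\geq0$. Hence $\Delta$ is orthogonal to $N^\perp$ as well as to $N$, and so $(\Delta,H)=0$. This contradicts the definition of $j$.
\end{proof}

\subsection{Growth of Witt coordinates}\label{sec-growth}
Let $\Omega$ be an algebraic closure of the Laurent series field over $k$, with its absolute value. Its valuation ring $\ofr$ is perfect and strictly henselian, with residue field $k$.

Fix a closed embedding $\Gcal\subset SL_{r,\ZZ_p}$, and write matrices in a basis of $\WW(k)^r$ consisting of eigenvectors of $\mu$. Each matrix entry then has a $\mu$-weight under conjugation. Let $e\geq1$ bound the absolute values of these weights. Elements of $P$ have nonzero entries only in weights $\leq0$, and elements of $\gfr$ only in weights $0,\pm1$. The part of $\gfr$ of negative weight is $\ufr$. Passing from $h$ to $h^\dagger$ multiplies the entries of weight $j$ by $p^{-j}$.

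Expand $x\in\Mat_r(\WW(\Omega))$ entrywise as $\sum_jp^j[x_j]$ and put $\|x\|_i=\max_{j<i}|x_j|$. Then $\|x\|_i\leq|\tau|$ if and only if $x\in[\tau]\Mat_r(\WW(\ofr))$ modulo $p^i$. It follows that $\|\cdot\|_i$ is ultrametric, submultiplicative and independent of the basis, and that $\|\sigma(x)\|_i=\|x\|_i^p$. On $SL_r$ we have $\|x\|_i\geq1$ and $\|x^{-1}\|_i\leq\|x\|_i^{r-1}$. For $h\in E_d(\Omega)$, the coefficients $h_0,\dots,h_{d-1}$ are those of its first component. We define
\[
\xi(h):=h_{d-1}h_0^{-1}\in\Mat_r(\Omega).
\]

\begin{proposition}\label{prop-growth}
There are positive integers $c,m,d_0$ such that the following holds for $d\geq d_0$. Let $h\in E_d(\Omega)$ and $g\in G_d(\ofr)$, and put $R=\max(|\xi(h)|,\|h\cdot g\|_d^m)\geq1$. Then:
\begin{enumerate}[(a)]
\item The distance from $\xi(h)$ to $\ufr\otimes\Omega$ is at most $R^{9/10}$.
\item For $b,b'\in E_d(\ofr)$, one has $|\xi(bhb')-\Ad(b_0)\xi(h)|\leq R^{9/10}$.
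\item If $R=1$, then $h\in E_d(\ofr)$.
\item If $h\cdot g\in G_d(\ofr)$, then $|h_0|\leq R^{cp^{-d}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lift $h$ to $K_\mu(\Omega)$. For $1\leq i\leq d$, consider the nonnegative numbers
\[
l_i=\log\|h\|_i,\qquad l_i^\dagger=\log\|h^\dagger\|_i,\qquad \eta_i=l_{\lceil i/2\rceil},\qquad\beta=\log\|h\cdot g\|_d .
\]
The letter $c$ denotes constants independent of $d,i,h,g$, which may increase from line to line.

\medskip\noindent\textbf{1) The Frobenius equation.}
We start from the familiar fact that a Frobenius equation bounds the poles of its solutions. From $\sigma(h^\dagger)\equiv(h\cdot g)^{-1}hg$ modulo $p^d$ we get
\begin{equation}\label{eq-frob}
p\,l_i^\dagger\leq l_i+r\beta .
\end{equation}
Also $l_{i-e}\leq l_i^\dagger$ for $i>e$. Iterating, we find
\begin{equation}\label{eq-eta}
l_1\leq\eta_i\leq cp^{-i/(2e)}l_i+r\beta .
\end{equation}

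\medskip\noindent\textbf{2) The coefficients of $h$ are nearly tangent to $G$.}
We claim that for $2\leq j\leq d$ and every $k$-linear form $\psi$ on $\Mat_r$ vanishing on $\gfr$,
\begin{equation}\label{eq-tangent}
\log|\psi(h_{j-1}h_0^{-1})|\leq l_{j-1}+c\,\eta_j .
\end{equation}
Let $\Pi$ run through a finite set of equations of $\Gcal$ in $\Mat_r$ over $\WW(k)$, and put $h'=\sum_{i<j-1}p^i[h_i]$. Taylor's formula gives
\[
0=\Pi(h)\equiv \Pi(h')+p^{j-1}[d\Pi_{h_0}(h_{j-1})]\pmod{p^j}.
\]
Expand $\Pi(h')$ into products of entries of the $p^i[h_i]$. A product which is nonzero modulo $p^j$ has at most one factor with $i\geq\lceil j/2\rceil$. Hence $\log|d\Pi_{h_0}(h_{j-1})|\leq l_{j-1}+c\,\eta_j$.

As $x$ varies in $G$, the forms $v\mapsto\psi(vx^{-1})$ define a section of the conormal bundle of $G$ in $\Mat_r$. This section is a combination of the $d\Pi$ with coefficients in $k[G]$. Evaluating at $h_0$ gives \eqref{eq-tangent}.

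\medskip\noindent\textbf{3) Only the last coefficient is large.}
Let $e<i\leq d$ and $i-e<j\leq i$. The nonzero entries of $h_{j-1}$ of weight $\geq j-i$ occur in $h^\dagger_0,\dots,h^\dagger_{i-1}$. Since $h_0^{-1}\in P$, the entries of $h_{j-1}h_0^{-1}$ of weight $\geq j-i$ have logarithmic size at most $l_i^\dagger+rl_1$.

If $j<i$, the remaining entries have weight $\leq-2$. As linear forms they vanish on $\gfr$, so \eqref{eq-tangent} applies to them. Thus $l_j\leq\max(l_{j-1},l_i^\dagger)+c\,\eta_i$. Starting from $l_{i-e}\leq l_i^\dagger$, and using \eqref{eq-frob} and \eqref{eq-eta}, we obtain
\begin{equation}\label{eq-step}
l_{i-1}\leq l_i^\dagger+c\,\eta_i\leq\bigl(p^{-1}+cp^{-i/(2e)}\bigr)l_i+c\beta .
\end{equation}

Now take $j=i=d$. A linear form vanishing on $\ufr$ is the sum of a form vanishing on $\gfr$ and a form involving only entries of weight $\geq0$. So the distance in (a) has logarithm at most $l_d^\dagger+c\,\eta_d$.

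For (b), let $h'=\sum_{i<d-1}p^i[h_i]$. Then $bhb'\equiv bh'b'+p^{d-1}[b_0h_{d-1}b'_0]$ modulo $p^d$. The difference in (b) is therefore $(bh'b')_{d-1}(b_0h_0b_0')^{-1}$, of logarithmic size at most $l_{d-1}+rl_1$. By \eqref{eq-step}, this is again at most $l_d^\dagger+c\,\eta_d$.

\medskip\noindent\textbf{4) Conclusion.}
Since $p\geq2$, we can fix $d_0$ and $c_1$ such that, for $d\geq d_0$, the logarithms of the errors in (a) and (b), as well as $l_{d-1}$, are at most $\frac23l_d+c_1\beta$, while $l_1\leq\frac16l_d+c_1\beta$. Take $m\geq30c_1$, so that $3c_1\beta\leq\frac1{10}\log R$. From $l_d\leq\max(l_{d-1},\log R+l_1)$ we deduce
\[
l_d\leq\tfrac65\log R+3c_1\beta,\qquad\text{hence}\qquad \tfrac23l_d+c_1\beta\leq\tfrac45\log R+3c_1\beta\leq\tfrac9{10}\log R .
\]
This proves (a) and (b). If $R=1$, then $\beta=l_d=l_d^\dagger=0$, which gives (c) because $E_d$ is closed in $G_d\times G_d$. If $\beta=0$, we multiply the inequalities \eqref{eq-step} for $e<i\leq d$. The product $\prod_i(1+cp^{1-i/(2e)})$ converges, so $l_1\leq cp^{-d}l_d$. This gives (d).
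\end{proof}

\subsection{Compactifying the torsor}\label{sec-compact}
Let $(X,\zeta)$ satisfy (i) and (ii), and fix a lift $(\Pcal,g)$ of level $d\geq d_0$. We may assume that $X$ is connected. Then $Y$ and $\Pcal$ are irreducible.

Since $X$ is proper, every $x\in\Pcal(\Omega)$ can be written $x=hx'$ with $x'\in\Pcal(\ofr)$ and $h\in E_d(\Omega)$. Put
\[
\xi(x)=\xi(h),\qquad R(x)=\max(|\xi(x)|,\|g(x)\|_d^m).
\]
By Proposition~\ref{prop-growth}(b), $R(x)$ is independent of $x'$, and $\xi(x)$ is well defined up to an error $R(x)^{9/10}$. For $b\in E_d(\ofr)$ we have
\begin{equation}\label{eq-equiv}
R(bx)=R(x),\qquad|\xi(bx)-\Ad(b_0)\xi(x)|\leq R(x)^{9/10}.
\end{equation}
By part (c) of the proposition, $R(x)=1$ if and only if $x\in\Pcal(\ofr)$.

As $E'_d$ is connected and solvable, $\Pcal\to Y^\pf$ has sections over a finite Zariski cover $(Y_j)$ of $Y$. Each section defines a matrix $\xi_j$ of regular functions on $\Pcal_{Y_j}$, and $\xi_j(x)$ is a valid choice of $\xi(x)$ when $x$ maps to $Y_j(\ofr)$. Let $s$ be the list of functions on $\Pcal$ consisting of $1$ and the entries of $g_0,\dots,g_{d-1}$, and let $s^m$ be the list of their $m$-th powers.

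Choose a normal variety over $Y$ with perfection $\Pcal$, on which $s$ and the $\xi_j$ are defined. Compactify it over $Y$, blow up outside $\Pcal$ and normalize. We get a normal proper variety $Z\to Y$ on which the fractional ideal generated by $s$ is invertible, and on which, over each $Y_j$, so is the one generated by $s^m$ and the entries of $\xi_j$. Write these ideals as $\Ocal(A)$ and $\Ocal(D_j)$, with $A$ and $D_j$ effective. The line bundle $\Ocal(A)$ is globally generated.

Let $x\in\Pcal(\Omega)\subset Z(\ofr)$ lie over $Y_j(\ofr)$. Local equations of $A$ and $D_j$ at the specialization of $x$ have absolute values $\|g(x)\|_d^{-1}$ and $R(x)^{-1}$ at $x$. Every closed point of $Z$ is such a specialization. The properties of $R$ and $\xi$ therefore translate as follows.
\begin{itemize}
\item The $D_j$ glue to a Cartier divisor $D\geq mA$, whose support is $Z\setminus\Pcal$.
\item The restrictions of the $\xi_j$ to $D_{\rm red}$, viewed as sections of $\Mat_r\otimes\Ocal(D)$, glue to a section $\bar\xi$. By Proposition~\ref{prop-growth}(a), it takes values in $\ufr\otimes\Ocal(D)$.
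\end{itemize}
In particular $\Ocal(D)|_{D_{\rm red}}$ is generated by the global sections $s^m$ and $\bar\xi$. Hence $D$ is nef, and so is
\[
N:=A+D .
\]

For an irreducible component $V$ of a closed flag stratum, let $Z_V$ be the closure of $\Pcal_V$ in $Z$, and put $\nu(V)=\nu(N|_{Z_V})$.

\begin{proposition}\label{prop-nu}
If $V$ is a component of $\overline Y_w$, then $\nu(V)\geq\dim G_{d,w}+n$.
\end{proposition}

\begin{proof}
Let $w'$ be a lower neighbor of $w$ and let $V'\subset V$ be a component of $\overline Y_{w'}$. We first show that $\nu(V)=\nu(V')+1$.

Choose $\phi\in k[G]$ vanishing on $G_{w'}$ but not identically on $G_w$. Choose $\psi\in k[G]$ vanishing on the other components of the zero set of $\phi$ in $G_w$, but not identically on $G_{w'}$. After raising them to a power of $p$, both give regular functions on $Z\setminus D$. For large $j$ they are thus sections of $\Ocal(jN)$ vanishing along $D$. Since $\zeta$ is smooth, $\phi$ is nonzero on $Z_V$ and $\psi$ is nonzero on $Z_{V'}$, and $Z_{V'}$ has codimension one in $Z_V$.

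Let $Z'\to Z_V$ be a smooth projective alteration \cite{dJ}, and let $Z'_\psi$ be the nonvanishing locus of the section $\psi$. Let $\Delta$ be the part of $\Div(\phi)$ formed by the components which meet $Z'_\psi$ and map into $Z_{V'}$. One of them maps onto $Z_{V'}$, so the maximum of $\nu(N|_F)$ over the components $F$ of $\Delta$ is $\nu(V')$. As $jN-\Delta$ is linearly equivalent to an effective divisor, we get $\nu(V)\geq\nu(V')+1$.

On the other hand, $V'$ is a connected component of $\overline Y_{w'}$. So the function $\phi$ is an equation of $\Delta$ in a neighborhood of $\Delta\cap Z'_\psi$, and $\Ocal(\Delta)$ is trivial on each $F\cap Z'_\psi$. Multiplying a trivialization by a power of $\psi$ shows that $(\Delta+cN)|_F$ is effective for suitable $c$. Lemma~\ref{lem-neg} gives $\nu(V')\geq\nu(V)-1$, as desired.

Every component of a stratum other than $Y$ lies in a component of a stratum whose length is larger by one. It follows that $\nu(V)-\ell(w)=\nu(Y)-\ell(w_0)$ for all $w$ and $V$. We bound this common value using the stratum of length zero, which is nonempty by (ii). On the closure of a fiber of $\Pcal\to Y^\pf$, the divisor $N$ is effective with affine complement, hence big. So the common value is at least $\dim E'_d$, and \eqref{eq-dim} completes the proof.
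\end{proof}

\section{Arbitrary strata}\label{sec-arbitrary}

We keep the setting of \S\ref{sec-compact}. Fix a component $V$ of $\overline Y_w$ and put $S=G_{d,w}$. Let $f\in H^0(V,\Lscr(\lambda))$ be nonzero, and view it as a function of weight $\lambda$ on $\Pcal_V$.

\subsection{The leading term at infinity}

\begin{proposition}\label{prop-leading}
The map $g:\Pcal_V\to S$ is dominant. Moreover, there are $a\in\QQ$ and an integer $q\geq1$, with $qa\in\ZZ$, such that:
\begin{enumerate}[(a)]
\item $0\leq a\leq cp^{-d}|\lambda|$, where $c$ depends only on $(G,\mu)$.
\item $|f(x)|\leq R(x)^a$ for all $x\in\Pcal_V(\Omega)$ with $g(x)\in S(\ofr)$.
\item Let $\Gamma$ be the set of reductions, modulo the maximal ideal of $\ofr$, of the triples
\[
\bigl(g(x),\ \tau\xi(x),\ \tau^{qa}f(x)^q\bigr),
\]
where $x$ is as in \textnormal{(b)} and $\tau\in\Omega$ satisfies $|\tau|=R(x)^{-1}<1$. Then $\Gamma$ is the set of $k$-points of a closed subscheme of $S\times(\ufr\setminus0)\times\mathbf A^1$ which is finite over $S\times(\ufr\setminus0)$.
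\item Some irreducible component $\Gamma_0$ of $\Gamma$ maps onto $S\times(\ufr\setminus0)$ and has last coordinate not identically zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z'\to Z_V$ be a smooth projective alteration, and keep the names $A,D,N$ for the pullbacks. A $p$-power of $f$ is a regular function on $Z'\setminus D$, so $\Div(f)$ is defined as a $\QQ$-divisor.

Let $F$ be a component of $D$ not contained in $A$. The sections $s^m$ of $\Ocal(D)$ vanish on $F$, so $\bar\xi$ generates $\Ocal(D)|_F$. We get a morphism
\[
(s,\bar\xi):F\to\overline S\times\PP(\ufr),
\]
where $\overline S$ is the projective closure of $S$ in the coordinates $s$. The divisor $N|_F$ is the pullback of $\Ocal(1,1)$. Call $F$ \emph{dominant} if this morphism is surjective. If $F$ is not dominant, Proposition~\ref{prop-nu} gives
\begin{equation}\label{eq-small}
\nu(N|_F)\leq\dim S+n-2\leq\nu(N)-2 .
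\end{equation}

Say that $a\in\QQ$ is a \emph{bound} if $\ord_F(f)+a\ord_F(D)\geq0$ for all dominant $F$. We claim that for any bound $a$,
\begin{equation}\label{eq-eff}
\Div(f)+aD+a'A\geq0\qquad\text{for }a'\gg0 .
\end{equation}
Write the left side as $\Delta^+-\Delta$, with $\Delta^+$ and $\Delta$ effective and without common components. For large $a'$, every component of $\Delta$ is a component of $D$ which is neither contained in $A$ nor dominant. Also $\Delta+cN\equiv\Delta^++(c-a)D+(c-a')A$. If $\Delta\neq0$, Lemma~\ref{lem-neg} contradicts \eqref{eq-small}. This proves the claim.

If some bound were negative, \eqref{eq-eff} would make $cA-N$ numerically equivalent to an effective divisor for large $c$. Since $A$ and $N$ are nef, this would give $\nu(N)\leq\nu(A)\leq\dim S$, contrary to Proposition~\ref{prop-nu}. Hence dominant components exist, and in particular $\Pcal_V\to S$ is dominant. Let $a\geq0$ be the least bound, and let $F_0$ be a dominant component at which equality holds. A point $x$ with $g(x)\in S(\ofr)$ lifts to $Z'(\ofr)$ and specializes outside $A$, so (b) follows from \eqref{eq-eff}.

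For (a), take $x$ specializing to a general point of $F_0$. Then $g(x)\in S(\ofr)$ and $|f(x)|=R(x)^a$, with $R(x)>1$. As $V$ is proper, we can write $x=hx'$ with $x'\in\Pcal_V(\ofr)$ and $h\in E'_d(\Omega)$. Then
\[
|f(x)|=|\lambda(h)|\,|f(x')|\leq|\lambda(h)|\leq|h_0|^{c|\lambda|},
\]
and Proposition~\ref{prop-growth}(d) gives (a).

Choose $q$ such that $qa\in\ZZ$ and $f^q$ is a rational function on $Z'$. By \eqref{eq-eff}, it is a section of $\Ocal(qaD)$ on $Z'\setminus A$. Let $\Theta$ be the $\mathbf G_m$-torsor of trivializations of $\Ocal(D)$ over $D_{\rm red}\setminus A$. After perfection, $(g,\bar\xi,f^q)$ is a morphism
\[
\Theta\to S\times(\ufr\setminus0)\times\mathbf A^1 .
\]
A pair $(x,\tau)$, with $x$ lifted to $Z'$, determines a $k$-point of $\Theta$, namely the specialization of $x$ with the trivialization given by multiplication by $\tau$. All $k$-points of $\Theta$ arise in this way. So the image of $\Theta(k)$ is $\Gamma$. The map $\Theta\to S\times(\ufr\setminus0)$ is proper, being a base change of $D_{\rm red}\setminus A\to S\times\PP(\ufr)$. This proves (c). For (d), take the image of $\Theta|_{F_0}$.
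\end{proof}

By \eqref{eq-equiv}, $\Gamma$ is stable under the action of $E'_d\times\mathbf G_m$ given by
\begin{equation}\label{eq-action}
(h,\kappa)\cdot(g,u,t)=\bigl(h\cdot g,\ \kappa\Ad(h_0)u,\ \kappa^{qa}\lambda(h)^qt\bigr).
\end{equation}
The group is connected, so it also preserves $\Gamma_0$.

\subsection{Proof of Theorem \ref{th-approx}}
Applying Proposition~\ref{prop-leading} to $f=1$ shows that $\Pcal_V\to S$ is dominant. Pullback of functions then gives $C_w^d\subset C_V$.

Now let $\lambda\in C_V$. The assertion is homogeneous in $\lambda$, so we may assume that there is a nonzero $f$ of weight $\lambda$. Consider the minimal polynomial of the last coordinate of $\Gamma_0$ over the perfect function field of $S\times\ufr$. Its constant term $\Psi$ is nonzero. It is regular on $S\times(\ufr\setminus0)$, because $\Gamma_0$ is finite over this normal scheme. Raise $\Psi$ to a sufficiently large power of $p$. By \eqref{eq-action}, there is then an integer $\delta\geq1$ such that $\Psi$ is a homogeneous polynomial of degree $a\delta$ in $u$, and
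\[
\Psi(h\cdot g,\Ad(h_0)u)=\lambda(h)^\delta\,\Psi(g,u)\qquad(h\in E_d').
\]

View $\Psi$ as a map $S\to\Sym^{a\delta}(\ufr^*)$, and choose a complete $B$-stable flag in the target. Take the smallest member of the flag containing the image of $\Psi$, and project to its one-dimensional quotient. We obtain a nonzero regular function on $S$ of weight $\delta\lambda+\chi$, where $\chi$ is a sum of $a\delta$ roots. Thus $\lambda+\chi/\delta\in\QQ_{\geq0}\,C_w^d$. By Proposition~\ref{prop-leading}(a), we have $|\chi/\delta|\leq cp^{-d}|\lambda|$. \qed

\section{Minimal and straight strata}\label{sec-exact}

In this section $(X,\zeta)$ satisfies (i)--(iii), and $V$ is a component of $\overline Y_w$.

\subsection{Strata with minimal generic zip}
An $E$-orbit $O\subset G$ is \emph{minimal} if its preimage $O_d\subset G_d$ is a single $E_d$-orbit for every $d$. Fix $\gamma\in K(k)$ lifting a point of $O$, and let $J_d\subset E_d$ be the stabilizer of its image in $G_d$. Write $h_L$ for the image of $h\in E_d$ in $L$.

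The image of $J_d$ in $L$ is finite for large $d$. Indeed, for each $i$ the images of the $J_d$ in $E_i$ form a decreasing sequence of closed subgroups, which stabilizes. The stable images form a surjective system, whose limit is the stabilizer of $\gamma$ in $K_\mu(k)$. With $b=\gamma\,\sigma(\mu(p))^{-1}$, this stabilizer lies in $\{h\in\Mat_r(\WW(k)):hb=b\sigma(h)\}$. The latter is a finitely generated $\ZZ_p$-module, so its image modulo $p$ is finite.

\begin{proposition}\label{prop-minimal}
Let $O$ be the $E$-orbit which meets $G_w$ in a dense open subset, and assume that it is minimal. If $J_{d_1}$ has finite image in $L$, then $C_V=C_w^{d_1}$.
\end{proposition}

The point is that the leading term of $f$ now lives on a finite cover of $G_{d_1,w}$ which does not depend on $d$. Its pole orders are integers and tend to zero with $p^{-d}$, so they vanish. Descending from that cover by symmetric functions is in the spirit of the norm constructions of \cite{IK,KosSiegel}.

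\begin{proof}
We already know that $C_w^{d_1}\subset C_V$. Let $f\in H^0(V,\Lscr(\lambda))$ be nonzero, and extend it by zero to $\overline Y_w$. Choose a lift of level $d\geq\max(d_0,d_1)$ and apply Proposition~\ref{prop-leading}.

\medskip\noindent\textbf{1) A function on a subvariety of $L$.}
The kernel of $E_d\to L$ lies in $E'_d$, and $\lambda$ is trivial on it. Hence $h\cdot\gamma\in G_{d,w}$ if and only if $h_L$ lies in the reduced closed subscheme
\[
\Sigma=\{l\in L:\ l\gamma_0\varphi(l)^{-1}\in G_w\},
\]
where $\gamma_0\in G(k)$ is the reduction of $\gamma$.

Choose a point of $\Gamma_0$ with first coordinate in $O_d$ and nonzero last coordinate, and let $(x,\tau)$ give rise to it. Then $g(x)\in O_d(\ofr)$. Since $\ofr$ is perfect and strictly henselian, there is $h_*\in E_d(\ofr)$ with $g(x)=h_*\cdot\gamma$. Put $x_0=h_*^{-1}x$, so that $g(x_0)=\gamma$. Let $u\in\ufr\setminus0$ be the reduction of $\tau\xi(x_0)$, and let $\tau^a$ denote a $q$-th root of $\tau^{qa}$.

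For $h_L\in\Sigma$, the value $f(hx_0)$ depends only on $h_L$. As $f$ is defined on $\overline Y_w$ before perfection, this value is a regular function on $\Sigma_\Omega$. So we can write
\[
\tau^af(hx_0)=\sum_i\kappa_i\,\phi_i(h_L),
\]
with $\kappa_i\in\Omega$ and linearly independent $\phi_i\in k[\Sigma]$. By \eqref{eq-equiv} and Proposition~\ref{prop-leading}(b), the left side lies in $\ofr$ when $h$ is a $k$-point. Hence all $\kappa_i$ lie in $\ofr$. The left side is a unit for $h=h_*$, so some $\kappa_i$ is a unit. Reducing the $\kappa_i$, we get a nonzero $\phi\in k[\Sigma]$ such that $h\mapsto\phi(h_L)$ has weight $\lambda$.

Let $h\in E_d(k)$ with $h_L\in\Sigma$ and $\phi(h_L)\neq0$. Then $hx_0\in\Pcal_V(\Omega)$, and by \eqref{eq-equiv} the pair $(hx_0,\tau)$ shows that
\[
\bigl(h\cdot\gamma,\ \Ad(h_L)u,\ \phi(h_L)^q\bigr)\in\Gamma .
\]
As $\Gamma$ is closed, the same holds for $\Omega$-points $h$. Now $\Gamma$ is finite over $G_{d,w}\times(\ufr\setminus0)$ and stable under $\mathbf G_m$. So an $\Omega$-point $(g,v,t)$ of $\Gamma$ with $g$ integral satisfies $|t|\leq|v|^{qa}$. Therefore
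\begin{equation}\label{eq-phi}
|\phi(h_L)|\leq|h_L|^{ra}\qquad\text{whenever }h\in E_d(\Omega)\text{ and }h\cdot\gamma\in G_{d,w}(\ofr).
\end{equation}

\medskip\noindent\textbf{2) Descent to level $d_1$.}
Let $J\subset L(k)$ be the finite image of $J_{d_1}$. The image $J'\subset J$ of $J_d$ is all of $J$. Indeed, $h\cdot\gamma\mapsto h_LJ'$ maps the fiber of $O_d\to O_{d_1}$ above $\gamma$ onto $J/J'$, and this fiber is connected.

The pairs $(h\cdot\gamma,h_L)$, for $h\in E_{d_1}$ with $h_L\in\Sigma$, form a $J$-torsor over the dense open subset $O_{d_1}\cap G_{d_1,w}$ of $G_{d_1,w}$. The second coordinate $l$ maps this torsor onto $\Sigma$. Let $\widetilde S$ be the normalization of $G_{d_1,w}$ in the torsor. Fix a normal model of $\widetilde S$, of finite type over $k$, on which $l$ is a rational map. Let $c_2$ bound the pole orders of the entries of $l$ along its prime divisors. None of these choices depends on $d$.

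Let $(g,l)$ be an $\Omega$-point of the torsor with $g\in G_{d_1,w}(\ofr)$. Lift $g$ to $G_{d,w}(\ofr)$. Since $O$ is minimal and $J'=J$, this lift equals $h\cdot\gamma$ for some $h\in E_d(\Omega)$ with $h_L=l$. So $|\phi(l)|\leq|l|^{ra}$ by \eqref{eq-phi}. Apply this to germs of curves through a general point of a prime divisor of the model. We find that the rational function $\phi(l)$ has a pole of order at most $rac_2$ there. Pole orders are integers, and $rac_2<1$ for large $d$ by Proposition~\ref{prop-leading}(a). For such $d$, the function $\phi(l)$ is regular on $\widetilde S$.

The elementary symmetric function of degree $\delta$ in the $J$-translates of $\phi(l)$ is then a regular function of weight $\delta\lambda$ on $G_{d_1,w}$. Since $\phi\neq0$, it is nonzero for some $\delta\geq1$. Hence $\lambda\in C_w^{d_1}$.
\end{proof}

\subsection{Straight strata}\label{sec-straight}
Let $\Ical\subset K(k)$ be the preimage of $B$. The map $h\mapsto\sigma(h^\dagger)$ sends $\Ical$ onto $z\Ical z^{-1}$. So $z^{-1}\sigma(\mu(p))^{-1}$ normalizes $\Ical$, and the element
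\[
\tilde w:=wz^{-1}\sigma(\mu(p))^{-1}
\]
of the extended affine Weyl group has length $\ell(w)$.

\begin{definition}
An element $w\in W$ is \underline{straight} if $\ell\bigl(\tilde w\,\sigma(\tilde w)\cdots\sigma^{i-1}(\tilde w)\bigr)=i\,\ell(w)$ for all $i\geq1$.
\end{definition}

We use the following theorem of He and Nie (\cite[Theorem 1.3]{Nie}; see also \cite{He}): under this length condition, $\Ical\tilde w\Ical$ is a single orbit for $\sigma$-conjugation by $\Ical$. By the substitution in \S\ref{sec-displays}, it says:
\begin{equation}\label{eq-nie}
\text{if $w$ is straight, the preimage of $BwBz^{-1}$ in $G_d$ is a single $E'_d$-orbit.}
\end{equation}
In particular, the $E$-orbit of $wz^{-1}$ is then minimal.

Recall the description of partial Hasse invariants \cite{GK19,GK18}. For $\chi\in X^*(T)$, there is a nowhere vanishing function $f_\chi$ on $BwBz^{-1}$, which is an eigenfunction for $B\times zBz^{-1}$ and has weight
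\[
\theta_w(\chi):=-w\chi+(z\chi)\circ\varphi .
\]
By Chevalley's formula, its order along $G_{ws_\alpha}$ is $\langle\chi,\alpha^\vee\rangle$, where $\alpha$ runs through the set $\Phi_w$ of positive roots such that $ws_\alpha$ is a lower neighbor of $w$. The map $\theta_w$ is invertible over $\QQ$, since for a suitable Euclidean norm it is the sum of an isometry and $p$ times an isometry. The cone of partial Hasse invariants is
\begin{equation}\label{eq-sbt}
C_{\Sbt,w}=\{\lambda\in X^*(T):\ \langle\theta_w^{-1}(\lambda),\alpha^\vee\rangle\geq0\ \text{ for all }\alpha\in\Phi_w\}.
\end{equation}

\subsection{Proof of Theorem \ref{th-exact}}\label{sec-proof-exact}
Part (d) is Proposition~\ref{prop-minimal}.

For (c), let $f$ be a nonzero regular function of weight $\lambda$ on $G_{d,w}$. After passing to a power, we may assume that $\lambda=\theta_w(\chi)$ with $\chi\in X^*(T)$. The quotient $f/f_\chi$ is $E'_d$-invariant, hence constant by \eqref{eq-nie}. So $f_\chi$ has no poles on $G_w$. Thus $C_w^d=C_{\Sbt,w}$ for all $d$. This cone is defined by non-strict linear inequalities, so Theorem~\ref{th-approx} gives $C_V=C_{\Sbt,w}$.

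For (a) and (b), it suffices to check that Proposition~\ref{prop-minimal} applies with $d_1=1$. Since $\dim E=\dim G$, the dimension of $J_1$ is the codimension of $O$. By the classification of $E$-orbits \cite[Theorems 7.5, 11.2, 11.3]{PWZ}, the open orbit is that of $1$. For split $G$, the orbits of codimension one are those of the reflections $s_\alpha$, where $\alpha$ is a simple root outside $I$.

In case (a), $O$ is the orbit of $1$, and $J_1$ is finite. The element $\tilde z=\sigma(\mu(p))^{-1}$ is a translation, and all $\sigma^i(\mu)$ are dominant, so lengths add and $z$ is straight. Hence $O$ is minimal.

In case (b), $O$ is the orbit of some $s_\alpha$. The element $v=s_\alpha z$ has length $n-1$, and $\tilde v=s_\alpha\,\mu(p)^{-1}$. Its square is $(2\mu-\alpha^\vee)(p)^{-1}$. As $2\mu-\alpha^\vee$ is dominant, this translation has length $2n-2$. So $v$ is straight and $O$ is minimal. Finally, the stabilizer of $s_\alpha$ is one-dimensional and contains the pairs $(x,s_\alpha^{-1}xs_\alpha)$ with $x$ in the root group $U_{-\alpha}\subset U$. These pairs form its identity component, which therefore maps trivially to $L$. \qed

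\subsection{Concluding remarks}\label{sec-conclusion}
We have not proved Conjecture~\ref{conj-intro} under its original hypotheses. Properness is needed to define $R(x)$, and a lift of bounded level gives only the estimate of Theorem~\ref{th-approx}. What Theorem~\ref{th-exact}(a) shows is that a proper counterexample would have to carry a $G$-zip which is not crystalline.

For a stratum whose generic zip is not minimal, we do not know whether $C_{Y,w}$ and $C_w^\infty$ agree on the boundary of $\overline{C_w^\infty}$. By Theorem~\ref{th-all}, they do whenever $C_w^\infty$ is finitely generated. Deciding this, and finding equations for $C_w^\infty$, are questions about the action of $E'_d$ on $G_{d,w}$ in which $X$ no longer appears.

\begin{thebibliography}{99}

\bibitem{And} F.~Andreatta. On two mod $p$ period maps: Ekedahl--Oort and fine Deligne--Lusztig stratifications. \emph{Math. Ann.} 385 (2023).

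\bibitem{BP} O.~B\"ultel and G.~Pappas. $(G,\mu)$-displays and Rapoport--Zink spaces. \emph{J. Inst. Math. Jussieu} 19 (2020).

\bibitem{dJ} A.~J. de Jong. Smoothness, semi-stability and alterations. \emph{Publ. Math. IH\'ES} 83 (1996).

\bibitem{DK17} F.~Diamond and P.~Kassaei. Minimal weights of Hilbert modular forms in characteristic $p$. \emph{Compos. Math.} 153 (2017).

\bibitem{DK25} F.~Diamond and P.~Kassaei. Cones of weights and minimal cones of the Goren--Oort strata in Hilbert modular varieties. arXiv:2505.17523.

\bibitem{GK18} W.~Goldring and J.-S. Koskivirta. Automorphic vector bundles with global sections on $G$-${\tt Zip}^{\mathcal Z}$-schemes. \emph{Compos. Math.} 154 (2018). arXiv:1701.00333.

\bibitem{GK19} W.~Goldring and J.-S. Koskivirta. Strata Hasse invariants, Hecke algebras and Galois representations. \emph{Invent. Math.} 217 (2019).

\bibitem{GKdiv} W.~Goldring and J.-S. Koskivirta. Divisibility of mod $p$ automorphic forms and the cone conjecture for certain Shimura varieties of Hodge-type. arXiv:2211.16817.

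\bibitem{GKGS} W.~Goldring and J.-S. Koskivirta. Griffiths--Schmid conditions for automorphic forms via characteristic $p$. arXiv:2211.16819.

\bibitem{He} X.~He. Geometric and homological properties of affine Deligne--Lusztig varieties. \emph{Ann. of Math.} 179 (2014).

\bibitem{IK} N.~Imai and J.-S. Koskivirta. Weights of mod $p$ automorphic forms and partial Hasse invariants. With an appendix by W.~Goldring. \emph{\'Epijournal G\'eom. Alg\'ebrique} 10 (2026). arXiv:2211.16207.

\bibitem{Inoue} K.~Inoue. Log prismatic Dieudonn\'e theory and its application to Shimura varieties. arXiv:2503.07379.

\bibitem{KM} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem{KosHilb} J.-S. Koskivirta. Cohomology vanishing for Ekedahl--Oort strata on Hilbert--Blumenthal Shimura varieties. arXiv:2311.18562.

\bibitem{KosSiegel} J.-S. Koskivirta. The cone conjecture for vector-valued Siegel automorphic forms. arXiv:2403.16093.

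\bibitem{MP} K.~Madapusi Pera. Toroidal compactifications of integral models of Shimura varieties of Hodge type. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).

\bibitem{MW} S.~Mao and P.~Wu. Canonical extensions of $p$-adic shtukas on toroidal compactifications of Shimura varieties. arXiv:2605.30086.

\bibitem{Nie} S.~Nie. Fundamental elements of an affine Weyl group. \emph{Math. Ann.} 362 (2015).

\bibitem{PWZ} R.~Pink, T.~Wedhorn and P.~Ziegler. Algebraic zip data. \emph{Doc. Math.} 16 (2011).

\bibitem{WZ} T.~Wedhorn and P.~Ziegler. Tautological rings of Shimura varieties and cycle classes of Ekedahl--Oort strata. \emph{Algebra Number Theory} 17 (2023).

\bibitem{XZ} L.~Xiao and X.~Zhu. Cycles on Shimura varieties via geometric Satake. arXiv:1707.05700.

\bibitem{Zhang} C.~Zhang. Ekedahl--Oort strata for good reductions of Shimura varieties of Hodge type. \emph{Canad. J. Math.} 70 (2018).

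\bibitem{Zhu} X.~Zhu. Affine Grassmannians and the geometric Satake in mixed characteristic. \emph{Ann. of Math.} 185 (2017).

\end{thebibliography}
\end{document}
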